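\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{Integral points on complements of many hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the number of $S$-integral points on the complement of at least
$129n^2|S|$ hyperplanes in general position in $\PP^n$ is bounded by a polynomial
in $|S|$ which depends only on $n$. We use this to extend the solution of the
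Erd\H{o}s--Tur\'an problem on prime factors to all dimensions: the scalar products
of two sets of $m$ integer vectors in general position have at least a fixed power
of $m$ distinct prime factors, where the known bound was of order $\log m$.
\end{abstract}

\section{Introduction}

Erd\H{o}s and Tur\'an \cite{ET34} proved that the pairwise sums of $m$ positive
integers have at least $c\log m$ distinct prime factors. Gy\H{o}ry, Stewart and
Tijdeman \cite{GST86} obtained the same bound for sums from two different sets.
Gy\H{o}ry, S\'ark\"ozy and Stewart \cite{GSS96} extended it to scalar products of
integer vectors, under a general position hypothesis. The logarithm in these
extensions has a common source. If only few primes occur, one obtains many
$S$-integral points on a complement of hyperplanes, and the general bounds for the
number of such points are exponential in $|S|$.

Erd\H{o}s asked whether the number of prime factors of the sums grows faster than
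$\log m$. This was answered affirmatively in 2026, see \cite[Appendix B.3]{AB26}.
Geometrically, sums correspond to points on the projective line.

Here we answer the same question for scalar products in every dimension, and for
the values of every polynomial $P(x,y)$ whose variables do not separate into two
factors. In both cases the number of prime factors is at least a power of $m$.
The reason is that the exponential bound for integral points can be replaced by a
polynomial one as soon as the number of hyperplanes is a suitable multiple of $|S|$.
This is, up to a factor depending on the dimension, the range in which Runge's
method applies.

The proof controls the images of the points under the logarithm maps at the places
of $S$, by bounds in which the coefficients of the hyperplanes do not appear. It
uses only linear algebra, the product formula and B\'ezout's theorem.

\section{The main statements}

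Let $K$ be a number field and $S$ a finite set of places of $K$ containing the
archimedean ones. We set $s=|S|$. Let $n\geq 1$, and let
$\ell_1,\dots,\ell_q\in K[x_0,\dots,x_n]$ be non-zero linear forms. For an integer
$t$ with $n\leq t<q$, the forms are in \emph{$t$-subgeneral position} if any $t+1$
of them span the space of all linear forms. General position is the case $t=n$.

We call $x\in\PP^n(K)$ an \emph{integral point} if no $\ell_i$ vanishes at $x$ and
all quotients $\ell_i(x)/\ell_1(x)$ are $S$-units. For instance, if the forms have
$S$-integral coefficients, every $S$-integral vector $x$ for which
$\ell_1(x)\cdots\ell_q(x)$ is an $S$-unit defines an integral point.

\paragraph{Integral points}
The bound in our first theorem depends neither on the forms nor on the field.

\begin{theorem}\label{thm:main}
Let $\ell_1,\dots,\ell_q$ be in $t$-subgeneral position, set $d=128nts$, and assume
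$q\geq d+t$. Then every irreducible subvariety $X\subset\PP^n_{\overline K}$
contains at most
\[
  \deg X\cdot\big(20\,s\,d^2\log d\big)^{\dim X}
\]
integral points. In particular, for $q\geq 129n^2s$ forms in general position there
are at most $C(n)\,(s^3\log 2s)^n$ integral points in $\PP^n$.
\end{theorem}

\begin{remark}
The Subspace Theorem gives uniform bounds for far fewer hyperplanes, see Evertse
\cite{Eve95}, but these bounds are exponential in $s$. For few hyperplanes no
polynomial bound exists. Indeed, for $n=1$ and $q=3$ the integral points are the
solutions of an $S$-unit equation, and Erd\H{o}s, Stewart and Tijdeman \cite{EST88}
showed that there can be $\exp(c\sqrt{s/\log s})$ of them.

For $q>ts$, Runge's method bounds the heights of the integral points in terms of the
heights of the forms, see Levin \cite{Lev08}. The resulting count depends on the
forms. We use Runge's argument as one step of the proof, in Lemma~\ref{lem:runge}.
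\end{remark}

\paragraph{Prime factors}
We write $\omega(N)$ for the number of distinct prime factors of a non-zero
integer $N$.

\begin{theorem}\label{thm:primes}\leavevmode
\begin{enumerate}
\item[(a)] Let $A,B\subset\Z^{n+1}$ be finite sets with $|A|\geq2$. Assume that no
two vectors of $A$ are proportional, that any $n+1$ vectors of $B$ are linearly
independent, and that $\langle a,b\rangle\neq0$ on $A\times B$. Then
\[
  1+\omega\Big(\prod_{a\in A,\,b\in B}\langle a,b\rangle\Big)\geq
  c(n)\min\Big\{|B|,\ \Big(\frac{|A|^{1/n}}{\log|A|}\Big)^{1/3}\Big\}.
\]
\item[(b)] Let $P\in\Z[x,y]$ have degree $k$ and not be of the form $g(x)h(y)$. Let
$A,B\subset\Z$ be finite sets with $|A|\geq 2$ and $P\neq0$ on $A\times B$. Then
\[
  1+\omega\Big(\prod_{a\in A,\,b\in B}P(a,b)\Big)\geq
  c(k)\min\Big\{|B|,\ \Big(\frac{|A|}{\log|A|}\Big)^{1/3}\Big\}.
\]
\end{enumerate}
The positive constants $c(n)$ and $c(k)$ depend only on $n$ and $k$, respectively.
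\end{theorem}

\begin{remark}
For $|A|=|B|=m$, part (a) gives $m^{1/(3n)-o(1)}$ prime factors in place of the
order $\log m$ obtained in \cite{GSS96}. A power of $m$ is the correct type of
growth, since the scalar products of the vectors $(1,a,\dots,a^n)$, $1\leq a\leq m$,
are at most $(n+1)m^{2n}$. We do not determine the best exponent. For the sums $a+b$
from two sets of comparable size we claim no improvement on the work described in
\cite{AB26}. The assumption on $P$ in part (b) cannot be omitted, as one sees from
$P=xy$ and powers of $2$.
\end{remark}

\paragraph{Matrices of units}
The last statement needs no general position at all.

\begin{theorem}\label{thm:matrices}
Every matrix of rank $r$ whose entries are $S$-units has a submatrix of rank one
which contains at least the fraction $(258\,r^2s)^{-4(r-1)}$ of all entries.
\end{theorem}

\begin{example}
The exponent in Theorem~\ref{thm:matrices} is optimal up to a constant factor. Let
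$H\geq2$ and consider the matrix $(\langle a,b\rangle)$ with
$a,b\in\{1,\dots,H\}^r$. It has rank $r$, and its entries are $S$-units in $\Q$ for
a set $S$ with $s\leq rH^2$. For a submatrix of rank one, the dimensions of the
spaces spanned by its row labels and by its column labels add up to at most $r+1$.
A subspace of dimension $e$ contains at most $H^e$ labels. So the submatrix contains
at most the fraction $H^{1-r}\leq(s/r)^{-(r-1)/2}$ of all entries.
\end{example}

\section{Widths of amoebas}

In this section and the next we work under the assumptions of
Theorem~\ref{thm:main}. Discarding forms only enlarges the set of integral points, so
we assume $q=d+t$. We set
\[
  j=32ts,\qquad\text{so that } d=4nj,\qquad\text{and}\qquad\Lambda=\log(4d).
\]
We fix a finite non-empty set $Y$ of integral points.

\paragraph{Thin sets}
Let $W_m$ be the space of functions $Y\to K$ of the form $F/\ell_1^m$, where $F$ is
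a form of degree $m$ over $K$. We have $K=W_0\subset W_1\subset\cdots$ and
$W_mW_{m'}\subset W_{m+m'}$. The functions
\[
  u_i=\ell_i/\ell_1\in W_1\qquad\text{and}\qquad u=u_1\cdots u_q
\]
take $S$-unit values.

A subset $Z\subset Y$ is \emph{thin} if some non-zero element of $W_d$ vanishes on
$Z$, and \emph{thick} otherwise. Thus a thin set lies on a hypersurface of degree
$d$ which does not contain $Y$. Our aim is to cover $Y$ by few thin sets.

The next two lemmas are known, cf.\ \cite{Spe30} and \cite{Toh10}. We include their
short proofs.

\begin{lemma}\label{lem:hilbert}
We have $\dim W_{d-j}\geq\frac12\dim W_d$.
\end{lemma}

\begin{proof}
Fix a monomial order. Then $N_m=\dim W_m$ is the number of monomials of degree $m$
outside the initial ideal of the homogeneous ideal of $Y$. These \emph{standard}
monomials are closed under taking divisors. Let each standard monomial $x^\gamma$ of
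degree $m$ send the weight $\gamma_i$ to $x^\gamma/x_i$, for every $i$ with
$\gamma_i>0$. It sends out total weight $m$. A monomial $x^\delta$ of degree $m-1$
receives at most $\sum_i(\delta_i+1)=m+n$. Hence
\[
  N_{m-1}\geq\frac{m}{m+n}N_m\geq\Big(1-\frac nm\Big)N_m .
\]
For $d-j<m\leq d$ we have $m\geq 3nj$. It follows that
$N_{d-j}\geq(1-\frac1{3j})^jN_d\geq\frac23N_d$.
\end{proof}

\begin{lemma}\label{lem:span}
The space $u^{-1}W_d$ is spanned by the functions $\prod_{i\in J}u_i^{-1}$, where
$J$ runs through the $t$-element subsets of $\{1,\dots,q\}$.
\end{lemma}

\begin{proof}
We show by induction on $m\leq d$ that the products $\ell_I=\prod_{i\in I}\ell_i$
with $|I|=m$ span the forms of degree $m$. If $|I|=m-1$, at least $t+1$ indices lie
outside $I$, and the corresponding $\ell_i$ span all linear forms. So the product of
$\ell_I$ with any linear form is a combination of the $\ell_{I\cup\{i\}}$,
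$i\notin I$. This gives the induction step. Now take $m=d$, divide by $\ell_1^du$,
and let $J$ be the complement of $I$.
\end{proof}

The point of Lemma~\ref{lem:span} is that the spanning functions have only $t$
factors, although they represent forms of the much larger degree $d$.

\paragraph{Amoebas}
We normalise the absolute values $|\cdot|_v$ in the usual way, so that the product
formula holds. At an archimedean place, $|\cdot|_v$ is the first or second power of
the modulus under an embedding $K\subset\C$. At every place we therefore have
\begin{equation}\label{eq:triangle}
  |x_1+\dots+x_m|_v\leq m^2\max_i|x_i|_v .
\end{equation}

\begin{lemma}\label{lem:minors}
Let $\Delta\neq0$ and $\Delta'$ be the determinants of two $N\times N$ matrices of
$S$-units. Assume that for each $v\in S$ all entries $x$ of both matrices satisfy
$|x|_v\leq e^{\tau_v}$, and set $\tau=\sum_{v\in S}\tau_v$. Then
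\[
  |\Delta'/\Delta|_v\leq (N!)^{2s}e^{N\tau}\qquad\text{for all }v\in S .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:triangle}, both $|\Delta|_v$ and $|\Delta'|_v$ are at most
$B_v=(N!)^2e^{N\tau_v}$. Since $\Delta$ is a non-zero $S$-integer, the product
formula gives $\prod_{v'\in S}|\Delta|_{v'}\geq1$. Hence
$|\Delta|_v^{-1}\leq\prod_{v'\in S\setminus\{v\}}B_{v'}$, and the claim follows.
\end{proof}

For $v\in S$, the \emph{amoeba} of a subset $Z\subset Y$ is its image under
\[
  \Log_v\colon Y\to\R^q,\qquad y\mapsto(\log|u_1(y)|_v,\dots,\log|u_q(y)|_v).
\]
Let $w_v(Z)$ be the diameter of this amoeba in the maximum norm, with
$w_v(\emptyset)=0$. The \emph{width} of $Z$ is
\[
  w(Z)=\sum_{v\in S}w_v(Z).
\]
Multiplying $\ell_2,\dots,\ell_q$ by $S$-units changes neither the integral points,
nor the spaces $W_m$, nor the widths. Given a non-empty $Z$, we may therefore arrange
that all $u_i$ take the value $1$ at some point of $Z$. Then
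\begin{equation}\label{eq:normal}
  e^{-w_v(Z)}\leq|u_i(z)|_v\leq e^{w_v(Z)}
  \qquad\text{for all } z\in Z,\ v\in S \text{ and all } i.
\end{equation}

\paragraph{Gaps between thick sets}
The following proposition is the main step. It says that two thick subsets of $Z$
cannot be separated at a place $v$ by more than a small multiple of $w(Z)$, plus a
universal term. We set
\[
  L(Z)=\frac{w(Z)}{8s}+\frac\Lambda4 .
\]

\begin{proposition}\label{prop:gap}
Let $Z\subset Y$, $v\in S$, $f\in W_1$ and $0<\alpha<\beta$. If both sets
\[
  Z_-=\{z\in Z:|f(z)|_v\leq\alpha\},\qquad Z_+=\{z\in Z:|f(z)|_v\geq\beta\}
\]
are thick, then $\log(\beta/\alpha)\leq L(Z)$.
\end{proposition}

\begin{proof}
We assume \eqref{eq:normal} and write $w=w(Z)$, $V=u^{-1}W_d$ and $N=\dim V$. For a
tuple $h=(h_1,\dots,h_p)\in V^p$ with $1\leq p\leq N$ and a non-empty subset
$T\subset Z$, set
\[
  \|h\|_T=\max_{y_1,\dots,y_p\in T}\big|\det\big(h_a(y_b)\big)_{a,b}\big|_v .
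\]

\emph{Step 1.} We claim that for every thick $T\subset Z$ and every such $h$,
\begin{equation}\label{eq:compare}
  \|h\|_Z\leq\kappa\,\|h\|_T,\qquad\text{where }\kappa=(2N)^{2sN}e^{Ntw}.
\end{equation}
Choose a basis $g_1,\dots,g_N$ of $V$ among the functions of Lemma~\ref{lem:span}.
Its values on $Z$ are $S$-units, of absolute value at most $e^{tw_{v'}(Z)}$ at each
place $v'\in S$. Since $T$ is thick, restriction to $T$ is injective on $V$. So
there are $z_1,\dots,z_N\in T$ with $\Delta=\det(g_a(z_c))\neq0$. For every $y\in Z$
there are then unique $\lambda_c(y)\in K$ such that
\[
  g(y)=\sum_{c=1}^Ng(z_c)\,\lambda_c(y)\qquad\text{for all }g\in V .
\]

Let $y_1,\dots,y_p\in Z$. The minor of the matrix $(\lambda_c(y_b))_{c,b}$ formed by
the rows $c_1<\dots<c_p$ equals $\Delta'/\Delta$, where $\Delta'$ is obtained from
$\Delta$ by replacing $z_{c_b}$ with $y_b$ for each $b$. By Lemma~\ref{lem:minors},
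its absolute value at $v$ is at most $(N!)^{2s}e^{Ntw}$. We expand the determinant of
\[
  \big(h_a(y_b)\big)=\big(h_a(z_c)\big)\big(\lambda_c(y_b)\big)
\]
by the Cauchy--Binet formula. There are at most $2^N$ terms, so \eqref{eq:triangle}
gives
\[
  \big|\det(h_a(y_b))\big|_v\leq4^N(N!)^{2s}e^{Ntw}\|h\|_T\leq\kappa\|h\|_T .
\]
This proves \eqref{eq:compare}.

\emph{Step 2.} Let $h=(h_1,\dots,h_p)$ be a basis of $u^{-1}W_{d-j}$. Both $h$ and
$f^jh=(f^jh_1,\dots,f^jh_p)$ belong to $V^p$. Applying \eqref{eq:compare} once with
$T=Z_-$ and once with $T=Z_+$, we find
\[
  \beta^{jp}\|h\|_{Z_+}\leq\|f^jh\|_{Z_+}\leq\kappa\|f^jh\|_{Z_-}
  \leq\kappa\,\alpha^{jp}\|h\|_{Z_-}\leq\kappa^2\alpha^{jp}\|h\|_{Z_+}.
\]
Here $\|h\|_{Z_+}>0$, because $Z_+$ is thick. Moreover $p\geq N/2$ by
Lemma~\ref{lem:hilbert}. Therefore
\[
  \log\frac\beta\alpha\leq\frac{2\log\kappa}{jp}
  \leq\frac4j\big(tw+2s\log(2N)\big)=\frac{w}{8s}+\frac{\log(2N)}{4t}.
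\]
Finally $2N\leq2(d+1)^n\leq(4d)^t$, so the right hand side is at most $L(Z)$.
\end{proof}

\begin{remark}
Comparing interpolation determinants by means of the product formula is in the
tradition of Bombieri and Pila \cite{BP89}. Proposition~\ref{prop:gap} may also be
viewed as a finite form of the equidistribution principle for small points of
Szpiro, Ullmo and Zhang \cite{SUZ97} and Bilu \cite{Bil97}. Thick sets take the place
of generic sequences.
\end{remark}

\begin{corollary}\label{cor:shrink}
Every $Z\subset Y$ has a subset $Z'$ such that $Z\setminus Z'$ is a union of at most
$2sq$ thin sets and
\[
  w(Z')\leq\frac{w(Z)}8+\frac{s\Lambda}4 .
\]
\end{corollary}

\begin{proof}
If $Z$ is thin, take $Z'=\emptyset$. Otherwise fix $v\in S$ and an index $i$. Let
$\alpha$ be the least value of $|u_i|_v$ on $Z$ for which
$\{z\in Z:|u_i(z)|_v\leq\alpha\}$ is thick. The set
$\{z\in Z:|u_i(z)|_v<\alpha\}$ is thin by the choice of $\alpha$. The set
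$\{z\in Z:|u_i(z)|_v>\alpha e^{L(Z)}\}$ is thin by Proposition~\ref{prop:gap}. We
remove these two sets for all $v$ and $i$. The remaining set $Z'$ satisfies
$w_v(Z')\leq L(Z)$ for every $v$, and hence $w(Z')\leq sL(Z)$.
\end{proof}

\section{Counting integral points}

We have no bound for $w(Y)$ at the outset, so it might seem that
Corollary~\ref{cor:shrink} has to be applied arbitrarily often. Runge's argument
prevents this: a thick subset cannot be much narrower than $Y$.

\begin{lemma}\label{lem:runge}
If $Z\subset Y$ is thick, then $w(Y)\leq2s^2(n+1)\big(w(Z)+2s\Lambda\big)$.
\end{lemma}

\begin{proof}
We assume \eqref{eq:normal} and set $\rho=\dim W_1\leq n+1$. Since $W_1\subset W_d$
and $Z$ is thick, there are $z_1,\dots,z_\rho\in Z$ such that evaluation at these
points is an isomorphism $W_1\to K^\rho$. Put
\[
  R=\rho^2(\rho!)^{2s}e^{\rho\,w(Z)} .
\]
From $\rho\cdot\rho!\leq\rho^\rho$ and $\log\rho\leq\Lambda$ we get
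$\log R\leq(n+1)(w(Z)+2s\Lambda)$.

Fix $y\in Y$ and $v\in S$, and let $M_v=\max_i|u_i(y)|_v$. Consider $t+1$ indices
$i$ with the smallest values of $|u_i(y)|_v$. The corresponding functions span $W_1$,
so they contain a basis $u_{i_1},\dots,u_{i_\rho}$. Every $u_i$ is a linear
combination of this basis. By Cramer's rule, the coefficients are quotients of
determinants formed from values of the functions $u_1,\dots,u_q$ at
$z_1,\dots,z_\rho$. Lemma~\ref{lem:minors} and \eqref{eq:triangle} give
\[
  M_v\leq R\max_b|u_{i_b}(y)|_v .
\]
Consequently, $|u_i(y)|_v\geq M_v/R$ holds for all but at most $t$ indices $i$.

Since $q>ts$, one index $i$ satisfies this inequality for all $v\in S$. As $u_i(y)$
is an $S$-unit, we obtain $\prod_{v\in S}M_v\leq R^s$. Moreover $M_v\geq1$, because
$u_1=1$. For every $i$ and $v$, the product formula now yields
\[
  R^{-s}\leq\prod_{v'\in S\setminus\{v\}}M_{v'}^{-1}\leq|u_i(y)|_v\leq M_v\leq R^s .
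\]
This holds for all $y\in Y$. Hence $w_v(Y)\leq2s\log R$, and we sum over $v\in S$.
\end{proof}

Sets of bounded width are dealt with at an archimedean place.

\begin{lemma}\label{lem:narrow}
Assume $|Y|\geq2$. Every $Z\subset Y$ with $w(Z)\leq s\Lambda$ is a union of at most
$82d$ thin sets.
\end{lemma}

\begin{proof}
We may assume that $Z$ is thick. Choose a non-constant $f\in W_1$. Its level sets
are thin. Choose an embedding $K\subset\C$ and let $v\in S$ be the corresponding
place. Among the closed discs in $\C$ which are centred at a point of $f(Z)$ and have
thick preimage in $Z$, take one of minimal radius. Let $c$ be its centre and $\alpha$
its radius. Then $\alpha>0$.

We have $L(Z)\leq\Lambda/2$, so $e^{L(Z)}\leq2\sqrt d$. Proposition~\ref{prop:gap},
applied to $f-c\in W_1$ at the place $v$, shows that
\[
  \{z\in Z:|f(z)-c|>2\sqrt d\,\alpha\}
\]
is thin. The values of $f$ on the rest of $Z$ lie in a disc of radius
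$2\sqrt d\,\alpha$. Among these values, choose a maximal set with mutual distances
greater than $\alpha/2$. Comparing areas shows that it has at most
$(8\sqrt d+1)^2\leq81d$ elements. The closed discs of radius $\alpha/2$ around its
elements cover all the remaining values. Their preimages in $Z$ are thin, by the
minimality of $\alpha$.
\end{proof}

\begin{theorem}\label{thm:cover}
If $|Y|\geq2$, then $Y$ is a union of at most $20\,sd\log d$ thin sets.
\end{theorem}

\begin{proof}
Let $\nu$ be the least integer with $8^\nu\geq20s^2(n+1)$. Since
$20s^2(n+1)\leq d^2/8$, we have $8^\nu\leq d^2$ and therefore $\nu\leq\log d$.
Starting from $Y$, we apply Corollary~\ref{cor:shrink} $\nu$ times. This removes at
most $2sq\nu$ thin sets and leaves a set $Z$ with
\[
  w(Z)\leq8^{-\nu}w(Y)+\tfrac27s\Lambda .
\]
If $Z$ is thick, Lemma~\ref{lem:runge} turns this into
\[
  w(Z)\leq\tfrac1{10}\big(w(Z)+2s\Lambda\big)+\tfrac27s\Lambda .
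\]
Then $w(Z)\leq s\Lambda$, and Lemma~\ref{lem:narrow} applies. So whether $Z$ is thin
or thick, it is a union of at most $82d$ thin sets. Using $q\leq\frac{129}{128}d$ and
$\log d\geq\log128$, the total number of thin sets is at most
\[
  2sq\nu+82d\leq3sd\log d+17d\log d\leq20\,sd\log d . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $\dim X$, the case of a point being trivial. Let $\dim X\geq1$.
It suffices to bound the size of any finite set $Y$ of integral points on $X$, and we
may assume $|Y|\geq2$. By Theorem~\ref{thm:cover}, $Y$ is covered by at most
$20sd\log d$ hypersurfaces of degree $d$, none of which contains $Y$. In particular,
none of them contains $X$.

By B\'ezout's theorem, each of these hypersurfaces meets $X$ in irreducible
components of dimension $\dim X-1$ whose degrees add up to at most $d\deg X$. The
induction hypothesis gives
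\[
  |Y|\leq20sd\log d\cdot d\deg X\cdot\big(20sd^2\log d\big)^{\dim X-1},
\]
which is the stated bound. The last assertion of the theorem is the case $t=n$,
$X=\PP^n$.
\end{proof}

\section{Prime factors and matrices of units}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
We take $K=\Q$. Let $S$ consist of the archimedean place and the primes dividing the
product under consideration, so that $s=1+\omega$. If $s>|A|$, both statements hold
for a small enough constant. We therefore assume $s\leq|A|$, which gives
$\log2s\leq2\log|A|$.

(a) If $|B|<129n^2s$, we are done. Otherwise the forms $\langle\,\cdot\,,b\rangle$,
$b\in B$, satisfy the assumptions of Theorem~\ref{thm:main} with $t=n$. The vectors
of $A$ define distinct integral points. Hence $|A|\leq C(n)(2s^3\log|A|)^n$, which
proves the claim.

(b) Write
\[
  P(x,y)=\sum_{i=0}^nf_i(x)g_i(y)
\]
with $f_i\in\Q[x]$, $g_i\in\Q[y]$ and $n$ minimal. The $f_i$ are linearly independent,
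and so are the $g_i$. All of them have degree at most $k$. Together with the
assumption on $P$, this gives $1\leq n\leq k$. If $|B|<129k^2s$, we are done, so we
assume the opposite.

For $b\in B$ set $\ell_b=\sum_ig_i(b)x_i$. For a non-zero vector $x$, the polynomial
$\sum_ix_ig_i(y)$ is non-zero and has at most $k$ roots. So the forms $\ell_b$ are in
$k$-subgeneral position, and Theorem~\ref{thm:main} applies with $t=k$.

The rational map $a\mapsto(f_0(a):\dots:f_n(a))$ is non-constant and has fibres of
size at most $k$. The closure of its image is an irreducible curve $X$ of degree at
most $k$. Since $\ell_b(f_0(a),\dots,f_n(a))=P(a,b)$ is an $S$-unit, the map is
defined on $A$ and sends $A$ to integral points of $X$. With $d=128nks$ we obtain
$|A|\leq k^2\cdot20sd^2\log d$. This is at most a constant depending on $k$ times
$s^3\log|A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
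Set $q=258r^2s$, $t=2r-1$ and $\varepsilon=(2q)^{-2}\geq q^{-4}$. Let $\rho\geq1$ be
minimal such that some $\rho$-dimensional subspace $U$ of the column space contains
at least the fraction $\varepsilon^{r-\rho}$ of the columns. The whole column space
qualifies, so $\rho\leq r$. If $\rho=1$, the columns in $U$ form the required
submatrix.

Assume $\rho\geq2$. By minimality, a proper subspace of $U$ contains at most the
fraction $\varepsilon$ of the columns lying in $U$. We draw $q$ of the columns in $U$
independently and uniformly at random. If $2r$ given draws fail to span $U$, then at
least $r+1$ of them lie in the proper subspace spanned by their predecessors among
these $2r$ draws. This has probability at most $2^{2r}\varepsilon^{r+1}$. Since
\[
  q^{2r}\,2^{2r}\varepsilon^{r+1}=\varepsilon<1,
\]
there is a choice of $q$ columns in $U$, repetitions allowed, any $2r$ of which
span $U$.

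We regard these columns as linear forms on the dual space $U^*$. They are in
$t$-subgeneral position on $\PP(U^*)=\PP^{\rho-1}$. Each row defines a coordinate
functional on $U$, and hence an integral point of $\PP(U^*)$. For $d=128(\rho-1)ts$ we
have $d+t\leq q$ and $20sd^2\log d\leq q^4$. By Theorem~\ref{thm:main}, at least the
fraction $q^{-4(\rho-1)}$ of the rows define one and the same point.

These rows, together with all columns in $U$, form a submatrix of rank one. It
contains at least the fraction $q^{-4(\rho-1)}\varepsilon^{r-\rho}\geq q^{-4(r-1)}$
of all entries.
\end{proof}

\end{document}
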